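\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\gen}[1]{\left\langle #1\right\rangle}
\newcommand{\cgen}[1]{\overline{\left\langle #1\right\rangle}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bd}{\mathbf{d}}
\begin{document}

\title{Words of bounded width in finite groups;\\ closed verbal subgroups of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $w$ be a word, that is, an element of a free group $F$ of finite rank. For a group $G$, let $G_w$ consist of the values of $w$ in $G$ and their inverses, and let $w(G)$ be the subgroup generated algebraically by $G_w$. We say that $w$ has \emph{width} $m$ in $G$ if each element of $w(G)$ is a product of $m$ elements of $G_w$. When $G$ is a finitely generated profinite group, $w(G)$ is known to be closed in each of the following cases:

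\begin{description}
\item[(A)] $w\notin F'$, or $w=[x_1,\ldots,x_n]$;
\item[(B)] $G$ is a pro-$p$ group and $w\notin F''(F')^p$.
\end{description}

Case (A) is due to Nikolov and Segal \cite{NS1}, \cite{NSP}, \cite{NS}. It includes their solution of Serre's problem on subgroups of finite index. Case (B) is due to Jaikin-Zapirain \cite{JZ}. Extending an example of Roman'kov \cite{R}, he also proved the converse: if $1\neq w\in F''(F')^p$, then $w(G)$ fails to be closed in some finitely generated pro-$p$ group.

One calls $w$ a \emph{J-word} if
\[
w\notin F''(F')^p\quad\text{for every prime }p.
\]
Thus a non-trivial word whose verbal subgroup is closed in all finitely generated profinite groups has to be a J-word. Segal \cite{S} showed that $w(G)$ is closed when $w$ is a J-word and the finitely generated profinite group $G$ is soluble.

The problem of finding all the words for which $w(G)$ is always closed is discussed in \cite{S2} and \cite{NSP}. In \cite[\S4]{N} Nikolov asks whether they are just the J-words, and proposes the Engel words as the next case to try. We answer this question in full.

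\subsection{Main results}

Compact groups are assumed to be Hausdorff, and $G^0$ is the identity component of $G$. For a topological group, `finitely generated' is meant topologically.

\begin{theorem}\label{main}
The following are equivalent for a word $w\neq1$.
\begin{description}
\item[(a)] $w$ is a J-word.
\item[(b)] For each $d$ there is a number $f(w,d)$ such that $w$ has width $f(w,d)$ in every finite $d$-generator group.
\item[(c)] $w(G)$ is closed in every finitely generated profinite group $G$.
\item[(d)] $w(G)$ is closed in every compact group $G$ such that $G/G^0$ is finitely generated.
\end{description}
\end{theorem}

Most of the work goes into the following theorem about abstract quotients.

\begin{theorem}\label{quot}
For each J-word $w$ there exist positive integers $c$ and $e$ with the following property. If $Q$ is a quotient of the underlying abstract group of a compact group $G$, and $w(Q)=1$, then
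\[
\gamma_{c+1}(Q^e)=1.
\]
If also $G/G^0$ is finitely generated, then $Q$ is virtually nilpotent.
\end{theorem}

The hypothesis on $w$ is necessary, since any other word is a law in the pro-$p$ completion of $C_p\wr\mathbb{Z}$ for some $p$. Our next result involves no bound on the number of generators.

\begin{corollary}\label{conseq}
Let $w$ be a J-word, and let $v$ be a word that is a law in every finite group in which $w$ is a law. Then there exists $m$ such that, in every finite group $G$, each value of $v$ is a product of $m$ elements of $G_w$.
\end{corollary}

Here $v$ need not be a consequence of $w$. Ol'shanskii \cite{O} constructed a law $w$ that holds in a non-abelian group but in no finite non-abelian group. For this word, a commutator is a product of boundedly many $w$-values in every finite group, although $[x,y]$ is not a product of $w$-values in the free group.

\subsection{Relators}

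Let $A$ be a subset of the free group of rank $d$, and let $\bg$ be a $d$-tuple in a finite group. One can alter $\bg$ modulo the normal closure of $A(\bg)=\{a(\bg)\mid a\in A\}$ so as to obtain a tuple $\bx$ for which $\gen{A(\bx)}$ is nilpotent: just make $\gen{\bx}$ as small as possible. The main new ingredient of this paper is a sharper statement for soluble groups. The alteration can be made using boundedly many conjugates of the \emph{new} values $a(\bx)$. In profinite language:

\begin{theorem}\label{rel}
Let $A$ be a finite subset of the free group of rank $d$, let $G$ be a prosoluble group and let $\bg\in G^{(d)}$. Then there exists $\bx\in G^{(d)}$ such that
\begin{description}
\item[(i)] $\cgen{A(\bx)}$ is pronilpotent;
\item[(ii)] each $g_ix_i^{-1}$ lies in the abstract normal closure of $A(\bx)$ in $G$.
\end{description}
\end{theorem}

\subsection{Overview, quoted results, notation}

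Let $w$ be a J-word. A theorem of Burns and Medvedev provides a word $\theta=[x_0^e,\ldots,x_c^e]$ that is a law in all finite groups satisfying $w$. Hence $\theta(G)\leq\overline{w(G)}$ in every profinite group $G$. Our task is to remove the bar and prove
\begin{equation}\tag{$*$}\label{star}
\theta(G)\leq w(G).
\end{equation}
When $w\in F'$ the group $\overline{w(G)}$ is usually not finitely generated, so the results of \cite{NS} cannot be applied to it. Instead we take one tuple $\bg$ at a time, and move it to a tuple $\bx$ for which $\theta(\bx)\in w(G)$ is already known. The elements that effect the move lie in an auxiliary finitely generated subgroup, and \cite{NS} is applied to that subgroup.

Theorem \ref{rel} is proved in Section \ref{relsec}. In Section \ref{solsec} we establish (\ref{star}) for prosoluble groups. The primes not dividing $e$ are dealt with all at once by Theorem \ref{rel}, and the remaining primes by means of a Sylow basis. Section \ref{sssec} reduces the general profinite case to the prosoluble one. The results stated above are deduced in Section \ref{appsec}.

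The plan of solving equations by lifting solutions through a chief series, while maintaining a side condition, comes from \cite{S1} and \cite{NS1}; our side conditions are of a different kind. Through the results quoted below, the main theorems depend on the classification of finite simple groups and on the solution of the restricted Burnside problem. We do not estimate $f(w,d)$.

\subsubsection{Facts about profinite groups}

For a profinite group $G$, let $G_0$ be the intersection of the open normal subgroups with almost simple quotient. Thus $G_0=G$ when $G$ is prosoluble. In general $G/G_0$ has a closed normal subgroup, with soluble quotient, that is a Cartesian product of non-abelian finite simple normal subgroups of $G/G_0$; see \cite[\S\S1.2, 5.1]{NS}.

\begin{proposition}[{\cite[Theorems 1.6, 1.7, 1.9, Corollary 1.8]{NS}}]\label{NS}
Let $G$ be a finitely generated profinite group and $Y$ a finite subset of $G$.
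\begin{description}
\item[(i)] For each $n\geq1$, the subgroup $G^n$ is open and $\gamma_n(G)$ is closed.
\item[(ii)] If $G=\cgen{Y}$, or if $G$ is prosoluble and $G=G'\cgen{Y}$, then $G'$ lies in the abstract normal closure of $Y$.
\item[(iii)] If $N$ is an abstract normal subgroup and $NG'=NG_0=G$, then $N=G$.
\end{description}
\end{proposition}

By Baire's theorem, $w(G)$ is closed in a compact group $G$ exactly when $w$ has finite width in $G$. A word has width $m$ in a profinite group exactly when it has width $m$ in all finite continuous quotients.

\subsubsection{Facts about words}

The variety defined by $F''(F')^p$ is generated by $C_p\wr\mathbb{Z}$. So the J-words are those that are laws in none of these wreath products, and the dichotomy theorem of Burns and Medvedev applies to them.

\begin{proposition}[{\cite{BM}}]\label{BM}
Let $w$ be a J-word. There exist $c,e\geq1$ such that $\gamma_{c+1}(Q^e)=1$ whenever $w(Q)=1$ and $Q$ is residually finite or virtually soluble.
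\end{proposition}

\noindent(By \cite{BM}, finitely generated soluble groups satisfying $w$ are virtually nilpotent. A virtually soluble group satisfying $w$ is therefore locally residually finite.)

\begin{proposition}[{\cite{R}; see also \cite{S}}]\label{Rom}
Every word has finite width in a finitely generated virtually nilpotent abstract group.
\end{proposition}

\subsubsection{Facts about finite groups}

We use the fact that finite simple groups are $2$-generated \cite{AG}, and the following.

\begin{proposition}[{\cite{J}, \cite{LS}}]\label{simple}
A word $w\neq1$ is a law in only finitely many non-abelian finite simple groups, and it has bounded width in the others.
\end{proposition}

\begin{proposition}[{\cite{LM}, \cite{Ga}}]\label{LM}
Suppose that the finite group $E$ has a unique minimal normal subgroup $M$, and that $E=M\gen{y_1,y_2}$. Then $E=\gen{y_1m_1,y_2m_2}$ for some $m_1,m_2\in M$.
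\end{proposition}

\noindent(Lucchini and Menegazzo show that $E$ is $2$-generated, and Gasch\"utz's lemma then supplies $m_1$ and $m_2$.)

\subsubsection{Notation}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$; longer commutators are left-normed. The set of $d$-tuples from $G$ is $G^{(d)}$. The subgroups $\gen{X}$, $G'$, $\gamma_n(G)$ and $G^n=\gen{g^n\mid g\in G}$ are generated algebraically. For an element $g$ of a finite or profinite group, $g=g_pg_{p'}$ is the decomposition into commuting $p$- and $p'$-parts. A \emph{chief factor} of a profinite group is a chief factor of one of its finite continuous quotients.

\section{Relators}\label{relsec}

Here we prove Theorem \ref{rel}. Let $W$ be the set of initial segments of the reduced words in $A$, including the empty word and the members of $A$ themselves. Put
\[
B=\{a^\lambda\mid a\in A,\ \lambda\in W\}.
\]
Given a finite group $G$ and $\bg\in G^{(d)}$, define for each $\bx\in G^{(d)}$ and each prime $p$
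\begin{align*}
D_p(\bx)&=\gen{b(\bx)_{p'}\mid b\in B},\\
L_p(\bx)&=\gen{D_p(\bx),\ g_1x_1^{-1},\ldots,g_dx_d^{-1}}.
\end{align*}

\begin{proposition}\label{finrel}
Let $G$ be a finite soluble group and $\bg\in G^{(d)}$. There exists $\bx\in G^{(d)}$ such that, for every prime $p$,
\begin{description}
\item[(a$_p$)] $D_p(\bx)$ is a $p'$-group;
\item[(b$_p$)] $[a(\bx)_p,\,a'(\bx)_{p'}]=1$ for all $a,a'\in A$;
\item[(c$_p$)] $L_p(\bx)$ has no quotient of order $p$.
\end{description}
\end{proposition}

It is important that $L_p(\bx)$ does not involve the $p$-parts of the elements $b(\bx)$. These will change, in a way we cannot control, when $\bx$ is adjusted to achieve (c$_p$).

\medskip

\begin{proof}
We use induction on $|G|$. Assume that $G\neq1$ and let $M$ be a minimal normal subgroup, an elementary abelian $q$-group. Let $\bar\bx$ be a solution for the image of $\bg$ in $G/M$. Then $\bar D=D_q(\bar\bx)$ is a $q'$-group. By the Schur--Zassenhaus theorem, $M$ has a complement $D$ in the inverse image of $\bar D$. Let $\sigma:\bar D\to D$ be the inverse of the quotient map.

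\medskip

\emph{Step 1: adapted lifts.} Call a lift $\bx$ of $\bar\bx$ \emph{adapted} if, for each $i$,
\[
\sigma(\beta)^{x_i}=\sigma(\beta^{\bar x_i})\quad\text{for all }\beta\in C_i:=\{\beta\in\bar D\mid\beta^{\bar x_i}\in\bar D\}.
\]
Adapted lifts exist. Indeed, if $x$ is any lift of $\bar x_i$, then $\sigma(C_i)^x$ and $\sigma(C_i^{\bar x_i})$ are complements to $M$ in the same group. So $\sigma(C_i)^{xm}=\sigma(C_i^{\bar x_i})$ for some $m\in M$. Put $x_i=xm$. The two sides of the required equation now lie in $D$ and agree modulo $M$, so they are equal.

Clearly, if $\bx$ is adapted and $c_1,\ldots,c_d\in\mathrm{C}_M(D)$, then $(c_1x_1,\ldots,c_dx_d)$ is adapted.

\medskip

\emph{Step 2: an adapted lift $\bx$ has $D_q(\bx)=D$, and satisfies every condition except perhaps} (c$_q$). For $a\in A$ put $\beta_a=a(\bar\bx)_{q'}$. If $\lambda\in W$ then
\[
\beta_a^{\lambda(\bar\bx)}=a^\lambda(\bar\bx)_{q'}\in\bar D.
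\]
The definition of an adapted lift implies that $\sigma(\beta)^{x_i^{\varepsilon}}=\sigma(\beta^{\bar x_i^{\varepsilon}})$ whenever $\varepsilon=\pm1$ and both $\beta$ and $\beta^{\bar x_i^{\varepsilon}}$ lie in $\bar D$. Since $W$ is closed under taking initial segments, induction on the length of $\lambda$ gives
\begin{equation}\label{conj}
\sigma(\beta_a)^{\lambda(\bx)}=\sigma\big(\beta_a^{\lambda(\bar\bx)}\big)\qquad(a\in A,\ \lambda\in W).
\end{equation}
Let $a,a'\in A$. As $a\in W$, and (b$_q$) holds for $\bar\bx$, we have
\[
\sigma(\beta_{a'})^{a(\bx)}=\sigma\big(\beta_{a'}^{a(\bar\bx)}\big)=\sigma\big(\beta_{a'}^{\beta_a}\big)=\sigma(\beta_{a'})^{\sigma(\beta_a)}.
\]
Thus $z_a=a(\bx)\sigma(\beta_a)^{-1}$ commutes with every $\sigma(\beta_{a'})$, and in particular with $\sigma(\beta_a)$. Also $z_a$ is a $q$-element, because its image in $G/M$ is $a(\bar\bx)_q$. Therefore
\[
a(\bx)_q=z_a,\qquad a(\bx)_{q'}=\sigma(\beta_a).
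\]
This proves (b$_q$). Together with (\ref{conj}) it shows that $b(\bx)_{q'}=\sigma(b(\bar\bx)_{q'})$ for all $b\in B$. Hence $D_q(\bx)=D$, and (a$_q$) holds.

Now let $p\neq q$. The groups $D_p(\bx)$ and $L_p(\bx)$ map onto $D_p(\bar\bx)$ and $L_p(\bar\bx)$, and the kernels are $q$-groups. This gives (a$_p$) and (c$_p$). The element $a(\bx)_p$ is a power of $\sigma(\beta_a)$, so it commutes with $a'(\bx)_q$. It commutes with the $\{p,q\}'$-part of $a'(\bx)$ because both lie in $D$ and their images in $\bar D$ commute. This gives (b$_p$).

\medskip

\emph{Step 3: condition} (c$_q$). Choose an adapted lift $\bx$ for which
\[
L=L_q(\bx)=\gen{D,u_1,\ldots,u_d},\qquad u_i=g_ix_i^{-1},
\]
has least possible order. Suppose that $L$ has a normal subgroup $V$ of index $q$. Then $D\leq V$. Put $E=L\cap M$. Since $L/E\cong L_q(\bar\bx)$ has no quotient of order $q$, we have $L=VE$. By coprime action $E=[E,D]\,\mathrm{C}_E(D)$, and $[E,D]\leq V$. So there exist $c_i\in\mathrm{C}_E(D)$ with $u_ic_i^{-1}\in V$.

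The lift $\bx'=(c_1x_1,\ldots,c_dx_d)$ is adapted, so by Step 2
\[
L_q(\bx')=\gen{D,u_1c_1^{-1},\ldots,u_dc_d^{-1}}\leq V<L.
\]
This contradicts the choice of $\bx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rel}]
The conditions of Proposition \ref{finrel} are preserved under homomorphisms. By compactness there is therefore a tuple $\bx\in G^{(d)}$ that satisfies them in every finite continuous quotient of $G$.

In such a quotient, the group $\gen{a(\bx)_p\mid a\in A}$ lies in $D_q(\bx)$ for all $q\neq p$, so it is a $p$-group. By (b$_p$), these groups commute with one another. This proves (i).

Put $u_i=g_ix_i^{-1}$ and $U=\cgen{B(\bx),u_1,\ldots,u_d}$, a finitely generated prosoluble group. By (c$_p$), the image of $u_i$ in any finite abelian continuous quotient of $U$ has order prime to $p$. This holds for every $p$, so $u_i\in\overline{U'}=U'$. Hence $U=U'\cgen{B(\bx)}$. By Proposition \ref{NS}(ii), $U'$ lies in the abstract normal closure of $B(\bx)$. The members of $B(\bx)$ are conjugate in $G$ to members of $A(\bx)$, and (ii) follows.
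\end{proof}

\section{Prosoluble groups}\label{solsec}

In this section and the next we fix a J-word $w$, take $c$ and $e$ from Proposition \ref{BM}, and put
\[
\theta=[x_0^e,x_1^e,\ldots,x_c^e].
\]
Thus $\theta(Q)=\gamma_{c+1}(Q^e)$ for every group $Q$. Each value of $\theta$ in a profinite group is a value in a finitely generated closed subgroup. So in proving (\ref{star}) we may always assume that $G$ is finitely generated.

\begin{lemma}\label{virt}
Let $G$ be a finitely generated profinite group and $N$ an abstract normal subgroup containing $w(G)$. The following are equivalent: $\theta(G)\leq N$; $\theta(H)\leq N$ for some open subgroup $H$; $G/N$ is virtually nilpotent; $G/N$ is virtually soluble.
\end{lemma}

\begin{proof}
The second statement implies the third because $H^e$ is open. The fourth implies the first by Proposition \ref{BM}. The other two implications in the cycle are trivial.
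\end{proof}

For a free group $F$ of finite rank, let $F_e$ be the intersection of the normal subgroups of finite index that contain $F^e$. It has finite index by Zelmanov's theorem \cite{Z}. A finitely generated virtually soluble group of finite exponent is finite, so
\begin{equation}\label{Fe}
\text{a homomorphism from $F$ to a virtually soluble group $Q$ maps $F_e$ into $Q^e$.}
\end{equation}

\subsection{Pronilpotent groups}

The next proof is Jaikin-Zapirain's argument by successive approximation \cite{JZ}; see also \cite[Chapter 4]{S}. We include it because we need all primes at once.

\begin{proposition}\label{nilp}
If $G$ is pronilpotent then $\theta(G)\leq w(G)$.
\end{proposition}

\begin{proof}
Let $F$ be a free group of finite rank with a homomorphism onto a dense subgroup of $G$, and let $t_1,\ldots,t_s$ generate $F_e$. Put $k=c+1$,
\[
E=F*\gen{z},\qquad E_1=F_e\gen{z^E}.
\]
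The group $Q=E/w(E)\gamma_{k+2}(E_1)$ is virtually nilpotent and satisfies $w$, so $\gamma_k(Q^e)=1$. By (\ref{Fe}), the images of $t_i$ and $[z,t_i]$ lie in $Q^e$. Hence for each $I=(i_1,\ldots,i_k)$ the commutator $\kappa_I=[z,t_{i_1},\ldots,t_{i_k}]$ has trivial image in $Q$. So there exists $\eta_I\in\gamma_{k+2}(E_1)$ with
\[
v_I:=\kappa_I\eta_I\in w(E).
\]

Let $H$ be the closure of the image of $F_e$, an open normal subgroup of $G$, and put $H_n=\gamma_n(H)$. For $h\in H$, extend the map $F\to G$ to $E$ by $z\mapsto h$, and write $v_I(h)$ etc.\ for the images. This map sends $E_1$ into $H$. We claim that
\begin{equation}\label{hensel}
v_I(hm)\equiv v_I(h)\,\kappa_I(m)\pmod{H_{n+k+1}}\qquad(h\in H,\ m\in H_n).
\end{equation}
Repeated use of $[ab,t]=[a,t]^b[b,t]$ gives this congruence with $\kappa_I$ in place of $v_I$. Two homomorphisms $E_1\to H$ that agree modulo $H_n$ agree on $\gamma_j(E_1)$ modulo $H_{n+j-1}$, by induction on $j$. So $\eta_I(hm)\equiv\eta_I(h)$. As $\kappa_I(m)$ is central in $H$ modulo $H_{n+k+1}$, the claim follows.

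The images of the $t_i$ generate $H$ topologically. Hence every element of $H_{n+k}$ is congruent modulo $H_{n+k+1}$ to a product $\prod_I\kappa_I(m_I)$ with $m_I\in H_n$. Let $X$ be the set of all products $\prod_Iv_I(h_I)$ with $h_I\in H$, the factors being taken in a fixed order. Then $X$ is a closed subset of $w(G)$, and it meets $H_{k+1}$ (take each $h_I=1$). By (\ref{hensel}) and induction, $H_{k+1}\subseteq XH_{n+k}$ for all $n\geq1$.

The closed subgroups $H_n$ intersect trivially, so $H_{k+1}\subseteq X\subseteq w(G)$. Thus $G/w(G)$ is virtually nilpotent, and Lemma \ref{virt} applies.
\end{proof}

\subsection{Primes not dividing $e$}

\begin{proposition}\label{large}
Let $G$ be a prosoluble group with a closed normal subgroup $D$ such that $G/D$ is abelian and the order of $D$ is prime to $e$. Then $\theta(G)\leq w(G)$.
\end{proposition}

\begin{proof}
Let $F$ be free on $x_0,\ldots,x_c$ and put $R=\gamma_{c+1}(F_e)$, so that $\theta\in R\leq F'$. The group $F/R$ is virtually nilpotent, hence finitely presented. So $R$ is the normal closure in $F$ of a finite set $A_0$.

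The group $F/w(F)\gamma_{c+1}(R)$ is virtually soluble and satisfies $w$. By (\ref{Fe}) and Proposition \ref{BM}, the image of $R$ in it is trivial. There is therefore a finite subset $A$ of $R$ such that
\begin{equation}\label{A0}
A_0\subseteq w(F)\,\gamma_{c+1}(\gen{A}).
\end{equation}

Let $\bg\in G^{(c+1)}$, and let $\bx$ be the tuple given by Theorem \ref{rel}. The pronilpotent group $P=\cgen{A(\bx)}$ lies in $D$, so $P=P^e$. By Proposition \ref{nilp},
\[
\gamma_{c+1}(P)=\theta(P)\leq w(P)\leq w(G).
\]
Now (\ref{A0}) shows that $A_0(\bx)\subseteq w(G)$, whence $R(\bx)\subseteq w(G)$. In particular $w(G)$ contains both $\theta(\bx)$ and $A(\bx)$. By Theorem \ref{rel}(ii), the tuples $\bg$ and $\bx$ are congruent modulo $w(G)$. So $\theta(\bg)\in w(G)$.
\end{proof}

\subsection{Coprime action}

\begin{lemma}\label{coprime}
Let $G$ be a profinite group, $P$ a closed subgroup, and $s\in\mathrm{N}_G(P)$ an element whose order is prime to that of $P$. Suppose that either
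\begin{description}
\item[(i)] $P$ is a pro-$p$ group for some prime $p$, or
\item[(ii)] $P$ is prosoluble, of order prime to $e$.
\end{description}
Then $s^e$ centralizes $P$ modulo $w(G)$.
\end{lemma}

\begin{proof}
(i) Let $F$ be free on $z,t$ and let $R=\gen{z^F}$. The metabelian group $F/R'w(F)$ satisfies $w$, hence $\theta$. So there is a word $v(z,t)\in w(F)\cap R$ with
\[
v\equiv[z,\underbrace{t^e,\ldots,t^e}_{c+1}]\pmod{R'}.
\]
It will suffice to show that each $g\in P$ has the form $v(x,s)h$ with $x\in P$ and $h\in\mathrm{C}_P(s^e)$. By compactness we may suppose that $G$ is finite, and we use induction on $|P|$.

Assume that $P\neq1$ and put $Z=\mathrm{Z}(P)$. Since $v$ is a word in the conjugates $z^{t^i}$, for $x\in P$ and $m\in Z$ we have
\[
v(xm,s)=v(x,s)v(m,s),\qquad v(m,s)=m^{(s^e-1)^{c+1}}.
\]
The action is coprime, so $\mathrm{C}_P(s^e)$ maps onto $\mathrm{C}_{P/Z}(s^e)$. By induction, $g=v(x,s)h\zeta$ with $h\in\mathrm{C}_P(s^e)$ and $\zeta\in Z$. Also $Z=[Z,s^e]\times\mathrm{C}_Z(s^e)$, and $s^e-1$ is bijective on the first factor. So $\zeta=v(m,s)\zeta_0$ with $m\in Z$ and $\zeta_0\in\mathrm{C}_Z(s^e)$. Then $g=v(xm,s)\cdot h\zeta_0$, as required.

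(ii) Let $x\in P$ and put $L=\cgen{x,s}$. Proposition \ref{large}, with $D=L\cap P$, gives $\theta(L)\leq w(G)$. By Proposition \ref{NS}(i), $L^e/\theta(L)$ is a nilpotent profinite group. It contains the images of $x$ and $s^e$. These have coprime orders, so they commute.
\end{proof}

\subsection{The general prosoluble case}

\begin{theorem}\label{sol}
If the profinite group $G$ has an open prosoluble subgroup, then $\theta(G)\leq w(G)$.
\end{theorem}

\begin{proof}
We may assume that $G$ is finitely generated and then, by Lemma \ref{virt}, that $G$ is prosoluble. Put $H=G^e$, an open normal subgroup.

We use P.~Hall's theory of Sylow bases (see \cite[Chapter I]{DH}), which extends to prosoluble groups by compactness. Choose a Sylow basis $\Sigma$ of $H$, that is, a family of pairwise permutable Sylow subgroups, one for each prime. Let $T$ be the intersection of the normalizers in $G$ of the members of $\Sigma$. All Sylow bases of $H$ are conjugate in $H$, so $G=HT$. The system normalizer $T\cap H$ covers $H/H'$. Therefore
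\begin{equation}\label{HT}
G=H'T.
\end{equation}

Let $\Pi$ be the finite partition of the primes whose blocks are the singletons $\{p\}$ with $p\mid e$, and the set of all primes not dividing $e$. For $\pi\in\Pi$, let $H_\pi$ be the Hall $\pi$-subgroup of $H$ determined by $\Sigma$. Then $T$ normalizes each $H_\pi$, and $H$ is the product of the $H_\pi$ in any order. By Propositions \ref{nilp} and \ref{large},
\begin{equation}\label{Hpi}
\theta(H_\pi)\leq w(G)\qquad(\pi\in\Pi).
\end{equation}

Let $X_\pi$ be the set of $e$th powers of $\pi$-elements of $T$, and let $Y_\pi$ be the abstract normal closure of $X_\pi$ in $H$. The members of $X_\pi$ are $\pi$-elements of $H$ that normalize $H_\pi$, so $X_\pi\subseteq H_\pi$. By Lemma \ref{coprime}, $X_\pi$ centralizes $H_\rho$ modulo $w(G)$ for each block $\rho\neq\pi$. Writing $H$ as a product with $H_\pi$ as the last factor, we see that
\[
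Y_\pi\leq H_\pi w(G).
\]
If $\rho\neq\pi$, it follows that $Y_\rho$ centralizes $X_\pi$ modulo $w(G)$. As $Y_\rho$ is normal in $H$, this gives $[Y_\rho,Y_\pi]\leq w(G)$.

Put $Y=\prod_{\pi\in\Pi}Y_\pi$. By (\ref{Hpi}), the image of $Y$ in $G/w(G)$ is a product of pairwise commuting subgroups each satisfying $\theta$. Thus $\theta(Y)\leq w(G)$.

Every element of $T$ is the commuting product of its $\pi$-parts, so $T^e\leq Y$. By (\ref{HT}),
\[
H=G^e\leq H'T^e\leq H'Y.
\]
Since $H_0=H$, Proposition \ref{NS}(iii) shows that $Y=H$. So $\theta(H)\leq w(G)$, and Lemma \ref{virt} completes the proof.
\end{proof}

\section{Non-abelian chief factors}\label{sssec}

Our aim in this section is

\begin{theorem}\label{prof}
If $G$ is any profinite group then $\theta(G)\leq w(G)$.
\end{theorem}

Call a non-abelian finite simple group \emph{small} if $w$ is a law in it. There are finitely many such groups. A chief factor is \emph{small} if it is a product of small simple groups. The first lemma will take care of the other simple groups.

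\begin{lemma}\label{dense}
Let $G$ be a finitely generated profinite group and $N$ a dense normal subgroup. If $w(G)\leq N$ and $NG'=G$, then $N=G$.
\end{lemma}

\begin{proof}
By Proposition \ref{NS}(iii) it suffices to show that $NG_0=G$, so we may assume that $G_0=1$. Then $G$ has a closed normal subgroup $T_1\times T_2$ with soluble quotient, where $T_1$ and $T_2$ are Cartesian products of non-abelian simple normal subgroups of $G$, those in $T_1$ being the small ones.

Proposition \ref{simple} gives $T_2=w(T_2)\leq N$. The simple factors of $T_1$ have distinct centralizers of bounded index in $G$, so $T_1$ is finite. As $N$ is dense we have $G=N\mathrm{C}_G(T_1)$, whence $T_1=[T_1,G]=[T_1,N]\leq N$. Thus $G/N$ is both soluble and perfect.
\end{proof}

\subsection{Small chief factors}

Let $M=\prod_{\omega\in\Omega}S_\omega$ be a non-abelian chief factor of $G$, with simple factors $S_\omega$. Then $G$ permutes $\Omega$ transitively. An element \emph{centralizes} $S_\omega$ if it fixes $\omega$ and acts trivially on $S_\omega$. We are going to find a finite subset of $w(G)$ that centralizes no $S_\omega$, simultaneously for almost all small $M$.

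\begin{lemma}\label{move}
Let $G$ be a profinite group, $H$ a closed normal subgroup, $P$ a Sylow $p$-subgroup of $H$, and $t\in G$. There exists $x\in P$ with the following property. If $M=\prod S_\omega$ is a non-abelian chief factor of $G$, of order divisible by $p$ and not centralized by $H$, and $\omega t\neq\omega$, then $t^xt^{-1}$ does not centralize $S_\omega$.
\end{lemma}

\begin{proof}
By compactness we may assume that $G$ is finite. Let $M$ be a minimal normal subgroup, and suppose inductively that $x_0\in P$ has the required property in $G/M$. Every chief factor of $G$ is $G$-isomorphic to $M$ or to a chief factor of $G/M$. So we may assume that $M=\prod S_\omega$ is non-abelian, lies in $H$ and has order divisible by $p$. We only have to choose $m\in P\cap M$ so that $x=x_0m$ has the required property for $M$.

Now $P\cap M=\prod P_\omega$, where $P_\omega$ is a Sylow $p$-subgroup of $S_\omega$. We have $|P_\omega|\geq3$, since a non-abelian simple group has no Sylow subgroup of order $2$. Put $t_0=t^{x_0}$ and $m=(m_\omega)$. Then $t^xt^{-1}$ centralizes $S_\omega$ if and only if $\omega t_0=\omega t$ and
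\begin{equation}\label{bad}
a^{m_\omega^{-1}t_0\,m_{\omega t}}=a^t\quad\text{for all }a\in S_\omega.
\end{equation}

When $\omega t\neq\omega$, condition (\ref{bad}) involves two different coordinates of $m$. As $S_\omega$ has trivial centre, once either coordinate is fixed there is at most one value of the other for which (\ref{bad}) holds. Each coordinate occurs in at most two of these conditions. So we can choose the $m_\omega$ one after another, avoiding at most two values each time, and make all the conditions fail.
\end{proof}

\begin{proposition}\label{K}
Let $G$ be a finitely generated profinite group. There exist a finite set $K\subseteq w(G)$ and an open normal subgroup $O$ of $G$ such that
\begin{description}
\item[$(\dagger)$] if $M$ is a small chief factor of $G$ that is not centralized by $O$, then no simple factor of $M$ is centralized by $K$.
\end{description}
\end{proposition}

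\begin{proof}
Put $E=G^e$ and $H=\gamma_{c+1}(E)$. Then $E$ is open and $H$ is closed. Since $G/\overline{w(G)}$ is residually finite, $H\leq\overline{w(G)}$.

For a prime $p$, let $Y_p$ be the set of elements $s^e$, where $s$ is a $p'$-element of $G$ normalizing some Sylow $p$-subgroup of $H$. This is a normal subset of $G$. By the Frattini argument, every $p'$-element of $G/H$ is the image of such an element $s$.

Let $p$ be odd. Each element of $G/H$ is the commuting product of a $2'$-element and a $p'$-element, so $E=H\gen{Y_2\cup Y_p}$. Consider
\[
N=(w(G)\cap E)\gen{Y_2\cup Y_p}\vartriangleleft E.
\]
The closure of $w(G)\cap E$ contains $H$, because $E$ is open. So $N$ is dense in $E$. Also $w(E)\leq N$, and $NE'=E$ because $H\leq E'$. By Lemma \ref{dense}, $N=E$. Hence $E$ is topologically generated by a finite subset $X_p$ of $w(G)\cup Y_2\cup Y_p$.

We associate to each $t\in X_p$ an element $k(t)\in w(G)$. If $t\in w(G)$, put $k(t)=t$. Otherwise $t=s^e$, where $s$ is an $\ell'$-element normalizing a Sylow $\ell$-subgroup $P$ of $H$, and $\ell\in\{2,p\}$. Take $x\in P$ as in Lemma \ref{move} and put $k(t)=t^xt^{-1}$. This lies in $w(G)$ by Lemma \ref{coprime}(i).

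Let $K$ consist of all the elements $k(t)$ obtained in this way, as $p$ runs over the odd primes that divide the order of some small simple group. Let $O$ be the intersection of $E$ with the centralizers of all small chief factors having at most $|G:E|$ simple factors. These centralizers have bounded index, so $O$ is open.

Let $M=\prod_{\omega\in\Omega}S_\omega$ be a small chief factor not centralized by $O$, and let $\omega\in\Omega$. Since $E/H$ is nilpotent and $E$ does not centralize $M$, neither does $H$. Since $|\Omega|>|G:E|$, the group $E$ does not fix $\omega$. The order of $M$ is divisible by $2$ and by some odd prime $p$, and some $t\in X_p$ moves $\omega$. Then $k(t)$ does not centralize $S_\omega$.
\end{proof}

\subsection{Lifting}

\begin{proposition}\label{lift}
Let $G$ be a finite group with a subset $K$ and a normal subgroup $O$ satisfying $(\dagger)$, and let $\bg\in G^{(d)}$. Then there exist $\bu\in G^{(d)}$ and $\by\in G^{(4)}$ such that the groups
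\[
X=\gen{u_1^{-1}g_1,\ldots,u_d^{-1}g_d},\qquad U=\gen{K,u_1,\ldots,u_d,y_1,\ldots,y_4}
\]
have the following properties:
\begin{description}
\item[(a)] $X\cap O$ is soluble;
\item[(b)] $U$ has no normal subgroup $V\supseteq K$ such that $U/V$ is of prime order or is a small simple group.
\end{description}
\end{proposition}

\begin{proof}
If $O=1$, take all the $u_i$ and $y_j$ to be $1$. Otherwise let $M\leq O$ be a minimal normal subgroup of $G$. By induction there is a solution in $G/M$, and we have to choose its lift $(\bu,\by)$.

For any lift, (a) holds provided that $X\cap M$ is soluble. If $V$ is a normal subgroup of $U$ that violates (b), then
\begin{equation}\label{suppl}
U=V(U\cap M),
\end{equation}
since otherwise $U\cap M\leq V$ and (b) would fail in $G/M$.

\medskip

\emph{Case 1: $M$ is abelian.} Choose the lift so that $|U|$ is minimal. If $V$ violated (b), then by (\ref{suppl}) we could choose all the $u_i$ and $y_j$ in $V$, contrary to minimality. So (a) and (b) hold.

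\medskip

\emph{Case 2: $M=\prod_{\omega\in\Omega}S_\omega$, where the $S_\omega$ are isomorphic to a non-abelian simple group $S$.} For $\Lambda\subseteq\Omega$ write $M_\Lambda=\prod_{\omega\in\Lambda}S_\omega$.

First choose $\bu$ so that $|X|$ is minimal. No proper subgroup of $X$ then supplements $X\cap M$. So $X\cap M$ lies in the Frattini subgroup of $X$, and (a) holds.

Next take any lifts $y_1,y_2$, and let $\Lambda$ be an orbit of $\gen{y_1,y_2}$ on $\Omega$. The group of automorphisms of $M_\Lambda$ induced by $M\gen{y_1,y_2}$ has $\mathrm{Inn}(M_\Lambda)$ as its unique minimal normal subgroup. By Proposition \ref{LM}, after multiplying $y_1$ and $y_2$ by elements of $M_\Lambda$ we may suppose that $\gen{y_1,y_2}$ induces the whole of this group. Such a change does not affect the action on the factors outside $\Lambda$. Treating each orbit in turn, we ensure that
\begin{description}
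\item[(I)] for each $\omega$, every inner automorphism of $S_\omega$ is induced by an element of $\mathrm{N}_U(S_\omega)$.
\end{description}

Finally take any lifts $y_3,y_4$. The orbits of $U$ on $\Omega$ do not depend on the choice of lifts. Let $\Lambda$ be one of them, of size $n\geq2$. A \emph{diagonal} of $M_\Lambda$ is a subgroup that projects isomorphically onto each of the $n$ factors. There are $|\mathrm{Aut}(S)|^{n-1}$ diagonals, and each is its own normalizer in $M_\Lambda$. So the proportion of pairs $(m_3,m_4)\in M_\Lambda^{(2)}$ such that $y_3m_3$ and $y_4m_4$ normalize a common diagonal is at most
\[
|\mathrm{Aut}(S)|^{n-1}\,|S|^{-2(n-1)}.
\]
This is less than $1$, because $S$ is $2$-generated and so $|\mathrm{Aut}(S)|<|S|^2$. Adjusting $y_3$ and $y_4$ on each orbit in turn, we ensure that
\begin{description}
\item[(II)] if $\Lambda$ is an orbit of $U$ with $|\Lambda|\geq2$, then $U$ normalizes no diagonal of $M_\Lambda$.
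\end{description}

Suppose now that $V$ violates (b), and put $D=U\cap M$. By (I), the projection of $D$ to $S_\omega$ is normal in $S_\omega$, so it is $1$ or $S_\omega$. Hence $D$ is a direct product of copies of $S$. By (\ref{suppl}), $U/V\cong D/(D\cap V)$. It follows that $U/V\cong S$, that $S$ is small, and that
\[
D=(D\cap V)\times\Delta,\qquad\text{where }\Delta=\mathrm{C}_D(D\cap V)\cong S.
\]
The subgroup $\Delta$ is normal in $U$ and meets $V$ trivially. So it is centralized by $V$, and hence by $K$.

Choose $\omega$ such that $\Delta$ has non-trivial projection to $S_\omega$, and let $\Lambda$ be the $U$-orbit of $\omega$. The projection of $\Delta$ to $M_\Lambda$ is a diagonal normalized by $U$. By (II), $\Lambda=\{\omega\}$. The projection $\Delta\to S_\omega$ is then a $U$-isomorphism, so $K$ centralizes $S_\omega$. But $M$ is small, and is not centralized by $O$ since $M\leq O$. This contradicts $(\dagger)$.
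\end{proof}

\subsection{Proof of Theorem \ref{prof}}

We may assume that $G$ is finitely generated. Let $N$ be the union of the groups $\cgen{Y}$, where $Y$ runs over the finite subsets of $w(G)$. This is an abstract normal subgroup of $G$ containing $w(G)$. By Proposition \ref{NS}(ii), the derived group of each $\cgen{Y}$ lies in $w(G)$, so
\begin{equation}\label{Nab}
N/w(G)\text{ is abelian.}
\end{equation}

Take $K$ and $O$ from Proposition \ref{K}, and let $\bg\in G^{(d)}$ with $d=c+1$. Proposition \ref{lift} applies to $G/O_1$ for every open normal subgroup $O_1\leq O$ of $G$. Its conclusions are preserved by the natural maps between these quotients. By compactness, there exist $\bu\in G^{(d)}$ and $\by\in G^{(4)}$ that satisfy the conclusions in all of them. Put $x_i=u_i^{-1}g_i$ and
\[
X=\cgen{x_1,\ldots,x_d},\qquad U=\cgen{K,u_1,\ldots,u_d,y_1,\ldots,y_4}.
\]
Then $X\cap O$ is prosoluble, and $U$ has no open normal subgroup $V\supseteq K$ such that $U/V$ is of prime order or is a small simple group.

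It follows that $U=U'\cgen{K}$, and so $U=U'(N\cap U)$. It also follows that $N\cap U$ is dense in $U$. For otherwise it would lie in a maximal open normal subgroup $V$ of $U$; then $V\supseteq K$, and $U/V$ would be a simple group satisfying $w$. Now Lemma \ref{dense} gives $U\leq N$.

Thus $\bg$ and $\bx$ are congruent modulo $N$. By Theorem \ref{sol}, $\theta(\bx)\in w(X)\leq N$. So $\theta(\bg)\in N$. As $\bg$ was arbitrary, Lemma \ref{virt} shows that $G/N$ is virtually nilpotent. By (\ref{Nab}), $G/w(G)$ is virtually soluble, and a second application of Lemma \ref{virt} gives $\theta(G)\leq w(G)$.\ \rule{0.5em}{0.5em}

\section{Applications}\label{appsec}

\subsection{Verbal subgroups in profinite groups}

\begin{theorem}\label{closed}
If $w$ is a J-word and $G$ is a finitely generated profinite group, then $w(G)$ is closed.
\end{theorem}

\begin{proof}
The subgroup $\theta(G)=\gamma_{c+1}(G^e)$ is closed by Proposition \ref{NS}(i), and it lies in $w(G)$ by Theorem \ref{prof}. Factoring it out, we may assume that $G$ is virtually nilpotent. Let $\Gamma$ be a finitely generated dense abstract subgroup. By Proposition \ref{Rom}, $w$ has some finite width $m$ in $\Gamma$. It then has width $m$ in every finite continuous quotient of $G$, hence in $G$.
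\end{proof}

\begin{proof}[Proof of Corollary \ref{conseq}]
Let $\Phi$ be the free profinite group on the variables of $v$. By Theorem \ref{closed}, $\Phi/w(\Phi)$ is a profinite group. Its finite continuous quotients satisfy $w$, hence $v$. So the element $v$ of $\Phi$ lies in $w(\Phi)$, and is a product of $m$ elements of $\Phi_w$ for some $m$. Apply to this equation the continuous homomorphisms from $\Phi$ to finite groups.
\end{proof}

\subsection{Verbal subgroups in compact groups}

The passage to compact groups follows the pattern of \cite[\S5.4]{NS}.

\begin{lemma}\label{conn}
If $w\neq1$ and $G$ is a compact group, then $(G^0)'\leq w(G)$.
\end{lemma}

\begin{proof}
The group $(G^0)'$ is an image of a Cartesian product $S=\prod S_i$ of compact connected simple Lie groups, and $S$ is perfect as an abstract group \cite[Theorems 9.2, 9.19]{HM}. Put $\bar S_i=S_i/\mathrm{Z}(S_i)$. Each $\bar S_i$ is abstractly simple and contains a non-abelian free group. So $\bar S_i=w(\bar S_i)$, and $w$ has finite width in $\bar S_i$.

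Hui, Larsen and Shalev \cite{HLS} proved that every element of a classical compact connected Lie group of sufficiently large rank is a product of two $w$-values. This covers all but finitely many isomorphism types of $\bar S_i$, so the widths are bounded. Hence $S=w(S)\mathrm{Z}(S)$, and $S=S'\leq w(S)$.
\end{proof}

\begin{theorem}\label{compact}
Let $w$ be a J-word and $G$ a compact group with $G/G^0$ finitely generated. Then $G^e$ is open, $\theta(G)\leq w(G)$, and $w(G)$ is closed.
\end{theorem}

\begin{proof}
The group $G^0$ is divisible \cite[Theorem 9.35]{HM}, so $G^e$ contains $G^0$ and is open by Proposition \ref{NS}(i). As $(G^0)'$ is closed \cite[Theorem 9.2]{HM}, Lemma \ref{conn} allows us to assume that $A=G^0$ is abelian. By Theorem \ref{prof}, $G/Aw(G)$ is virtually nilpotent. So $G/w(G)$ is virtually soluble, and $\theta(G)\leq w(G)$ by Proposition \ref{BM}.

It remains to prove that $w(G)$ is closed. If $B\leq A$ is closed and normal in $G$, then so is $[B,G^e]$ \cite[\S5.4]{NS}. Hence $[A,G^e,\ldots,G^e]$, with $c$ entries $G^e$, is a closed normal subgroup contained in $\theta(G)$. We factor it out. Then $G^e$ stabilizes a finite series in $A$, so $G$ acts on $A$ as a virtually nilpotent group.

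By \cite[Theorem 9.41]{HM} we have $G=DA$ for some closed profinite subgroup $D$, which we may take to be finitely generated. Let $\Gamma$ be a finitely generated dense abstract subgroup of $D$. Regard $A$ as a right $D$-module, and suppose that $w\in F$ has $k$ variables. There are elements $\partial_1,\ldots,\partial_k\in\mathbb{Z}F$ such that
\[
w(\bd)^{-1}\,w(d_1a_1,\ldots,d_ka_k)=\sum_{i=1}^k a_i\,\partial_i(\bd)\qquad(\bd\in D^{(k)},\ a_i\in A).
\]
Let $B$ be the sum of the subgroups $A\partial_i(\bd)$ over all $i$ and all $\bd\in D^{(k)}$. Then $B$ is normal in $G$ and $w(G)=w(D)B$.

The image of $\mathbb{Z}\Gamma$ in $\mathrm{End}(A)$ is left Noetherian, being a quotient of the group ring of a finitely generated virtually nilpotent group. So the left ideal generated by the $\partial_i(\bd)$ with $\bd\in\Gamma^{(k)}$ is generated by finitely many of them, say $\rho_1,\ldots,\rho_n$. The closed subgroup $A\rho_1+\cdots+A\rho_n$ contains $A\partial_i(\bd)$ for all $\bd\in\Gamma^{(k)}$, and by continuity for all $\bd\in D^{(k)}$. It is therefore equal to $B$. Since $w(D)$ is closed by Theorem \ref{closed}, so is $w(G)=w(D)B$.
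\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
Take $c$ and $e$ as in Proposition \ref{BM}. Given $\bg\in G^{(c+1)}$, put $L=\cgen{\bg}$. Then $L/L^0$ is finitely generated, so $\theta(\bg)\in w(L)\leq w(G)$ by Theorem \ref{compact}. Since $Q$ is a quotient of $G/w(G)$, we get $\gamma_{c+1}(Q^e)=\theta(Q)=1$. If $G/G^0$ is finitely generated then $G^e$ is open, so $Q^e$ has finite index in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{compact} shows that (a) implies (d), and (d) trivially implies (c). Jaikin-Zapirain's converse to (B), quoted in the introduction, shows that (c) implies (a). If (c) holds, then $w$ has some finite width $f(w,d)$ in the free profinite group of rank $d$, and hence in every finite $d$-generator group; this is (b). Finally, if (b) holds then $w$ has width $f(w,d)$ in every $d$-generator profinite group, which gives (c).
\end{proof}

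\end{document}
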